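# Real zeros of $L'(s,\chi_d)$ and of Fekete polynomials: the two conjectures of Baker and Montgomery

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baker and Montgomery conjectured that, for almost all fundamental discriminants $d$, two counts have order $\log\log|d|$: the zeros of $L'(s,\chi_d)$ in $[1/2,1]$, and the zeros of the Fekete polynomial in $(0,1)$. We prove the first conjecture, with the asymptotic formula $\log\log|d|/(\pi\sqrt{2e})$ and a central limit theorem. We disprove the second: almost all Fekete polynomials have at least $(\log|d|)^{1-o(1)}$ such zeros, and at most $|d|^{o(1)}$. The same method gives $(\log x)^{1-o(1)}$ sign changes for the partial sums of a random multiplicative function. All results are unconditional.

## 1. Introduction

Let $d\ne1$ be a fundamental discriminant, $\chi_d$ its quadratic character, and $F_d(x)=\sum_{1\le n<|d|}\chi_d(n)x^n$ its Fekete polynomial. For $\Re w>0$ and $\Re s>0$,
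$$S(w):=\sum_{n\ge1}\chi_d(n)e^{-nw}=\frac{F_d(e^{-w})}{1-e^{-|d|w}},\qquad \Gamma(s)L(s,\chi_d)=\int_0^\infty S(w)w^{s-1}\,dw.\tag{1}$$
Fekete observed that $L(s,\chi_d)$ has no positive zero if $F_d$ has no zero in $(0,1)$.

Let $N_d$ be the number of zeros of $F_d$ in $(0,1)$, and $R_d$ the number of zeros of $L'(s,\chi_d)$ in $[1/2,1]$. Our results hold whether or not multiplicities are counted. Write $\log_k$ for the $k$-fold logarithm.

Baker and Montgomery [BM] proved that $N_d\to\infty$ along a set of density one, by finding sign changes of $L'/L$. They conjectured that, for almost all $d$,
$$\text{(A)}\quad R_d\asymp\log_2|d|,\qquad\qquad \text{(B)}\quad N_d\asymp\log_2|d|.$$
See [LN, Conjecture 1.1] and [KLM, Conjecture 1.1]. The best previous results are the following.

- Klurman, Lamzouri and Munsch [KLM] proved $R_d\gg\log_2|d|/\log_4|d|$ for almost all $d$, and the same bound for $N_d$ for almost all $d>0$.
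- Lamzouri and Nath [LN] proved $R_d\ll\log_2|d|\log_3|d|$ for almost all $d=8m$ with $m>0$ odd and squarefree.
- One has $N_d\ll|d|^{1/2}$ for all $d$ [BEK], and $N_d\le X^{1/4+o(1)}$ for at least $X^{1-o(1)}$ discriminants up to $X$ [KLM].

We prove (A) in a sharp form and disprove (B).

**Theorem 1.** *Let $\kappa=1/(\pi\sqrt{2e})$. There is a constant $\sigma>0$ such that, for $d$ uniform among the fundamental discriminants with $|d|\le X$,*
$$\frac{R_d-\kappa\log_2|d|}{\sigma\sqrt{\log_2|d|}}\ \Longrightarrow\ \mathcal N(0,1)\qquad(X\to\infty).$$
*In particular, $R_d\sim\kappa\log_2|d|$ for almost all $d$.*

**Theorem 2.** *There is an absolute constant $C$ such that, for every $\varepsilon>0$ and almost all $d$,*
$$\frac{\log|d|}{(\log_2|d|)^{C}}\le N_d\le|d|^{\varepsilon}.$$

By Descartes' rule applied to $F_d(x)/(1-x)$, the lower bound also holds for the number of sign changes of $\sum_{n\le N}\chi_d(n)$, $N<|d|$. We expect the typical order of $N_d$ to be $\log|d|$, but we do not prove a matching upper bound. We also do not treat the variant of (B) for prime moduli in [CGPS].

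Let $f$ be a Rademacher random multiplicative function: it is supported on squarefree integers, and the $f(p)$ are independent uniform signs. Its partial sums change sign infinitely often [AHZ]. Improving on [GH], it was shown in [KLM] that almost surely there are $\gg\log_2x/\log_4x$ sign changes up to $x$.

**Theorem 3.** *There is an absolute constant $C$ such that, almost surely, for all large $x$ the function $u\mapsto\sum_{n\le u}f(n)$ has at least $\log x/(\log_2x)^C$ sign changes in $[1,x]$.*

### Method

Our starting point is the work of Buraczewski, Dong, Iksanov and Marynych [BDIM]. They showed that random Dirichlet series near $s=1/2$, and their zeros, are described locally by the Gaussian functions $\mathcal I(\alpha;u)=\int_0^\infty x^\alpha e^{-ux}\,dB(x)$, where $B$ is Brownian motion. Expected zero counts for Gaussian coefficients were found in [AFM]. We use the stationary process
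$$\mathcal G(t)=2e^{-t}\,\mathcal I(\tfrac12;e^{-t}),\qquad \mathbb E\,\mathcal G(t)\mathcal G(t')=\operatorname{sech}^2\frac{t-t'}2 .$$
We couple $-2e^{-t}\frac{L'}{L}(\frac12+e^{-t},\chi_d)$ with $1+\mathcal G(t)$ on almost all of $[0,\log_2|d|]$, so that they have the same number of zeros there.

The main difficulty lies next to $s=1/2$, where $L$ may vanish. We handle it by an upper bound for $L$ in terms of its Euler product that loses only a power of $\log_2|d|$. One-sided bounds in this spirit appear in [RS]. Our proof needs no zero-density theorem or mollified moment.

The lower bound in Theorem 2 uses (1) at non-real $s$. Near the segment $\frac12+i[1,2]$, the $L$-function has peaks of height $(\log|d|)^{1-o(1)}$, and these force $S$ to oscillate. This is a quantitative relative of Pólya's principle linking sign changes to non-real singularities of a Mellin transform. We find the peaks by Bramson's truncated second moment method, following its use for the zeta function in [ABH, ABBRS].

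## 2. Notation and tools

It suffices to prove Theorems 1 and 2 for $d$ uniform among the fundamental discriminants with $X<|d|\le2X$. We write $\chi=\chi_d$, and "w.h.p." means with probability $1-o(1)$ as $X\to\infty$. Put
$$\ell=\log_2X,\quad z_0=\exp(\ell^{10}),\quad z=X^{1/\ell^{25}},\quad T=\ell^{-28}\log X,\quad \eta=\ell^{-4},$$
$$\mathcal L(w)=L(\tfrac12+w,\chi),\qquad \mathcal L_x(w)=\prod_{p\le x}\bigl(1-\chi(p)p^{-1/2-w}\bigr)^{-1},\qquad D=\prod_{p\mid d}(1+p^{-3/4}).$$
Since $\mathbb P(n\mid d)\ll1/n$, we have $\mathbb ED\ll1$. So $D\le\log\ell$ w.h.p., and we use this without further mention. Note that $\sum_{p\mid d}(\log p)/p\ll\log D$.

We quote four known results.

**Orthogonality** [GS, Lemma 4.1]. Let $\mathbb X$ be completely multiplicative, with independent values $\mathbb X(p)$ equal to $\pm1$ with probability $p/(2p+2)$ each, and to $0$ otherwise. Then
$$\mathbb E\chi(n)=\mathbb E\mathbb X(n)+O\bigl(\sqrt{n/X}\bigr).\tag{2}$$

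**Heath-Brown's large sieve** [HB, Corollary 2]. For every $\delta>0$,
$$\mathbb E\Bigl|\sum_{n\le N}a_n\chi(n)\Bigr|^2\ll_\delta(XN)^\delta(1+N/X)\sum_{mn=\square}|a_ma_n|.\tag{3}$$

**Prime sums.** By the prime number theorem and partial summation, for $2\le a<b$, $0\le\epsilon\le1$ and $0<|\alpha|\le4$,
$$\sum_{a<p\le b}p^{-1-\epsilon-i\alpha}\ll\frac1{|\alpha|\log a}.\tag{4}$$

**Level crossings** ([Sl]; see also [AW, Chapter 10]). Consider a centred stationary Gaussian process with smooth covariance $r$, where $r(0)=1$ and $r,r',r''$ decay exponentially. Its number of crossings of a level $a$ in $[0,\ell]$ has mean $\ell\sqrt{-r''(0)}\,e^{-a^2/2}/\pi$. After centring and division by $\sqrt\ell$, this number converges to a nondegenerate normal law.

For $\mathcal G$ we have $-r''(0)=1/2$. So the number $\mathcal Z(I)$ of zeros of $1+\mathcal G$ in an interval $I$ satisfies
$$\mathbb E\mathcal Z(I)=\kappa|I|,\qquad \ell^{-1/2}\bigl(\mathcal Z([0,\ell])-\kappa\ell\bigr)\Longrightarrow\mathcal N(0,\sigma^2),\quad\sigma>0.\tag{5}$$

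**Lemma 1.** *(a) For complex $a_n$,*
$$\mathbb E\Bigl|\sum_{n\le N}a_n\chi(n)\Bigr|^2\ll(1+N^2/X)\sum_{mn=\square}|a_ma_n|.$$

*(b) Let $\Delta$ be a disc and $Y(w)=\sum_{p\le x}a_p(w)\chi(p)$. Suppose that the $a_p$ are holomorphic, with $\sum|a_p|^2\le V$, on the concentric disc of twice the radius. If $x^{2k}\le X$, then*
$$\mathbb E\sup_\Delta|Y|^{2k}\ll(2k-1)!!\,V^k\le(kV)^k.$$

*(c) Take $M$ such triples $(Y,\Delta,V)$, with $x\le z$ and $2\le M\le e^{\ell^2}$. With probability $1-O(1/M)$, each satisfies $\sup_\Delta|Y|\ll\sqrt{V\log M}$.*

*Proof.* Fix a Schwartz function $\omega\ge\mathbf 1_{[-1,1]}$ such that $\int\omega(x)e^{-2\pi i\xi x}dx$ vanishes for $|\xi|>1$. Majorize the sum over $d$ by a sum over all integers $b$, with weight $\omega(b/(2X+5N^2))$, and expand the square. The Kronecker symbol $b\mapsto(\frac b{mn})$ has period dividing $4mn$, and has mean zero unless $mn$ is a square. In Poisson summation only the zero frequency survives. This gives (a).

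For (b), apply (a) to $Y(w)^k$. If $p_1\cdots p_{2k}$ is a square, the primes can be matched in equal pairs, and there are $(2k-1)!!$ matchings. The sub-mean-value inequality then handles the supremum. Part (c) follows from Markov's inequality with $k=\lceil\log M\rceil$. ∎

**Lemma 2.** *Let $m\le\ell^3$ and $Y=\sum_{z_0<p\le z}\chi(p)a_p$, where $a_p\in\mathbb R^m$ and $|a_p|_\infty\ll p^{-1/2}$. Let $\mathbf n$ be an independent standard Gaussian vector. Then the law of $Y+\eta\mathbf n$ is within total variation distance $O(e^{-\ell^3})$ of $\mathcal N(0,\sum a_pa_p^{\mathsf T}+\eta^2\mathrm{Id})$.*

*Proof.* Let $|\xi|_\infty\le\ell^7$ and $b_p=\xi\cdot a_p$. Then $b_p\ll\ell^{10}p^{-1/2}$ and $V:=\sum b_p^2\ll\ell^{21}$.

Expand $e^{i\xi\cdot Y}$ to order $2k-1$, where $k=\lceil\ell^{22}\rceil$. By Lemma 1(b), the remainder has mean $\ll(V/2)^k/k!\le e^{-k}$. The same holds with $\mathbb X$ in place of $\chi$. By (2), the moments of order less than $2k$ for $\chi$ and for $\mathbb X$ differ by $O(X^{-1/2}(\ell^{11}z)^{2k})=O(X^{-1/3})$. Hence
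$$\mathbb Ee^{i\xi\cdot Y}=\prod_{z_0<p\le z}\Bigl(1-\frac p{p+1}(1-\cos b_p)\Bigr)+O(e^{-k})=e^{-V/2}+O(z_0^{-1/2}).$$

Adding $\eta\mathbf n$ multiplies the characteristic function by $e^{-\eta^2|\xi|^2/2}$. The integral of this factor over $|\xi|_\infty>\ell^7$ is at most $\exp(-\ell^6/4+O(m\log\ell))$. By Fourier inversion, the two densities differ by $O(e^{-\ell^6/5})$ everywhere. Finally, the cube $|x|_\infty\le\ell^3$ has volume $e^{O(m\log\ell)}$ and carries all but $O(e^{-\ell^4})$ of the Gaussian law. ∎

**Lemma 3.** *Let $\varphi$ be holomorphic and bounded by $M$ on a closed disc. Let $\Delta'$ be the concentric disc with $1-1/K$ times its radius, and let $a\in\Delta'$. Then $\varphi$ has at most $8K^2\log(M/|\varphi(a)|)$ zeros in $\Delta'$.*

*Proof.* Rescale to the unit disc. For a zero $\rho\in\Delta'$, put $b_\rho=(\rho-a)/(1-\bar a\rho)$. Then
$$1-|b_\rho|^2=\frac{(1-|a|^2)(1-|\rho|^2)}{|1-\bar a\rho|^2}\ge\frac1{4K^2}.$$
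Jensen's formula gives $\sum_\rho\log(1/|b_\rho|)\le\log(M/|\varphi(a)|)$. ∎

## 3. Comparing $L$ with its Euler product

Let $\mathfrak a=0$ if $d>0$ and $\mathfrak a=1$ if $d<0$. Put
$$\gamma(w)=\Gamma\Bigl(\frac14+\frac{\mathfrak a+w}2\Bigr),\qquad t_d=\frac12\log\frac{|d|}\pi.$$
The functional equation says that $\Xi(w)=e^{t_dw}\gamma(w)\mathcal L(w)$ is entire and even. Put also
$$y_j=\exp(e^j),\quad P_j=\sum_{p\le y_j}\frac{\chi(p)}{\sqrt p},\quad J=\lfloor\ell\rfloor-3,\quad y=y_J,\quad\Phi=\exp(P_J+J/2).$$
Thus $X^{1/55}\le y\le X^{1/20}$. Since $\mathbb EP_J^2\ll\ell$, we have $1\le\Phi\le\log X$ w.h.p.

**Proposition 4.** *W.h.p., for all $w$ with $|\Re w|\le1$,*
$$|\gamma(w)\mathcal L(w)|\ll\ell^5\,\Phi\,(1+|w|\log X)\,X^{\max(0,-\Re w)}.$$

*Proof.* **Step 1: partial Euler products.** For $3\le j\le J$ let
$$Q_j(v)=\prod_{p\le y_j}\Bigl(1+\frac{\chi(p)}{p^{1/2+v}}\Bigr),\qquad Y_j(v)=\sum_{p\le y_j}\frac{\chi(p)(p^{-v}-1)}{\sqrt p},\qquad Z_j=\sup_{|\Re v|\le e^{-j}}\frac{|Y_j(v)|}{(1+e^j|v|)^{1/4}}.$$
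For $p\le y_j$ and $\Re v\ge-4e^{-j}$ we have $|p^{-v}-1|\ll\min(1,|v|\log p)$. Hence
$$\sum_{p\le y_j}\frac{|p^{-v}-1|+|p^{-v}-1|^2}p\ll\log(2+e^j|v|).\tag{6}$$
Apply Lemma 1(b) to the discs of radius $2e^{-j}$ centred at $ine^{-j}$, $n\in\mathbb Z$. This gives
$$\mathbb EZ_j^8\ll\sum_n\frac{\log^4(2+|n|)}{(1+|n|)^2}\ll1.$$

Now expand logarithms to second order, and use (6) at $2v$ for the quadratic terms. For $\Re v\ge-e^{-j}$, both $\log|\mathcal L_{y_j}(v)|-j/2$ and $\log|Q_j(v)|+j/2$ are equal to
$$P_j+\Re Y_j(v)+O\bigl(\log D+\log(2+e^j|v|)\bigr).\tag{7}$$
For $|\Re v|\le e^{-j}$ we have $|Y_j(v)|\le2Z_j^2+\frac18(1+e^j|v|)^{1/2}$. By fourth moments,
$$\sum_{j=3}^J\mathbb P\Bigl(P_j-P_J+2Z_j^2>\frac{J-j}2+\log\ell\Bigr)\ll\sum_{n\ge0}\frac{(1+n)^2}{(n+\log\ell)^4}=o(1).$$
Therefore w.h.p.
$$|\mathcal L_{y_j}(v)|+e^j|Q_j(v)|\le\ell^2\Phi\exp\bigl(\tfrac14|e^jv|^{1/2}\bigr)\qquad(3\le j\le J,\ |\Re v|\le e^{-j}).\tag{8}$$

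**Step 2: the functional equation.** Define
$$\Theta(t)=\frac1{2\pi i}\int_{(2)}\gamma(v)\mathcal L(v)e^{tv}\frac{dv}v,$$
so that $\Theta(t)\ll e^{2t}$. Let $|\Re w|\le1$. Cauchy's formula and the evenness of $\Xi$ give
$$\Xi(w)=\frac1{2\pi i}\int_{(2)}\Xi(v)\frac{2v\,dv}{v^2-w^2}=2\Theta(t_d)+2w\int_0^\infty\Theta(t_d-x)\sinh(wx)\,dx.$$
Since $e^{2t_d}\asymp X$, it suffices to prove that w.h.p.
$$|\Theta(t_d)|+\frac1{\log X}\int_0^{t_d}|\Theta(t)|\,dt\le\ell^5\Phi.\tag{9}$$

**Step 3: decomposition into scales.** Let $\psi(v)=(1+v/4)\exp(2-\sqrt{4+v})$. It is holomorphic for $\Re v>-4$, and $\psi(v)=1+O(v^2)$ near $0$. Moreover,
$$|\psi(v)|\ll e^{-|v|^{1/2}/2}\quad(\Re v\ge-3),\qquad|\psi(v)|\ge e^{-|v|^{1/2}}\quad(\Re v\ge0).\tag{10}$$
Write $1=\sum_{j=3}^J\psi_j(v)$, where
$$\psi_3(v)=1-\psi(e^4v),\qquad\psi_j(v)=\psi(e^jv)-\psi(e^{j+1}v)\ \ (3<j<J),\qquad\psi_J(v)=\psi(e^Jv).$$

In the $j$-th piece of $\Theta$ we use the factorization
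$$\mathcal L(v)=\zeta_d(1+2v)\,Q_j(v)\,A_j(v).$$
Here $\zeta_d(s)=\zeta(s)\prod_{p\mid d}(1-p^{-s})$, and $A_j(v)=\sum\chi(m)m^{-1/2-v}$ runs over squarefree $m$ with no prime factor $\le y_j$. Thus
$$\Theta(t)=\sum_{j=3}^J\frac1{2\pi i}\int_{(2)}\mathcal K_j(v)Q_j(v)A_j(v)e^{tv}\,dv,\qquad\mathcal K_j(v)=\frac{\gamma(v)\zeta_d(1+2v)\psi_j(v)}v.$$
Put $c_j=-e^{-j}$ for $j<J$, and $c_J=e^{-J}$. For $j<J$, the double zero of $\psi_j$ cancels the double pole at $0$. So every $\mathcal K_j$ is holomorphic for $\Re v\ge c_j$. By Stirling's formula and (10),
$$|\mathcal K_j(v)|\ll De^{2j}\exp\bigl(-\tfrac12|e^jv|^{1/2}\bigr)\qquad(\Re v=c_j).\tag{11}$$
For $j=3$ the decay comes from $\gamma$.

Let $1\le k\le\frac12\log X+2$ be an integer, and let $t\in[k-1,k]$. Split $A_j=A^-_{j,k}+A^+_{j,k}$ according as $m\le e^k$ or $m>e^k$. We claim that
$$\mathbb E|A^-_{j,k}(v)e^{kv}|^2\ll1\quad(\Re v=c_j),\qquad\mathbb E|A^+_{j,k}(v)e^{kv}|^2\ll1\quad(\Re v=2).\tag{12}$$
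By Lemma 1(a), the first mean is $\ll\sum_{m\le e^k}m^{-1}(m/e^k)^{-2c_j}$, summed over $m$ with no prime factor $\le y_j$. The upper bound sieve gives $O(xe^{-j})$ such integers in $(1,x]$, so this sum is $O(1)$. For the second mean, Lemma 1(a) shows that the block $e^{k+n}<m\le e^{k+n+1}$ has $L^2$-norm $O(e^{-n})$. This proves (12).

Move the integral containing $A^-_{j,k}$ to $\Re v=c_j$. By (8) and (11), w.h.p. we have $|\Theta(t)|\ll\ell^3\Phi B_k$ for all such $k$ and $t$, where
$$B_k=\sum_{j=3}^J\Bigl(e^j\int_{(c_j)}|A^-_{j,k}(v)e^{kv}|\,e^{-|e^jv|^{1/2}/4}\,|dv|+\int_{(2)}|A^+_{j,k}(v)e^{kv}|\,e^{-|v|/2}\,|dv|\Bigr).$$
By (12), $\mathbb EB_k\ll\ell$. The point $t_d$ lies in a deterministic interval of length less than $1$. Markov's inequality now gives (9). ∎

**Proposition 5.** *W.h.p. the following hold.*

*(a) For $\Re w\ge0$ and $|w|\le1$,*
$$\mathcal L(w)-\mathcal L_y(w)\ll\ell^5\Phi\exp\bigl(|w\log X|^{1/2}\bigr)\,y^{-\Re w/2}.$$

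*(b) For $0\le\Re w\le1$, we have $\bigl|\sum_{p\le z}\chi(p)p^{-1/2-w}\bigr|\le C\ell+|\Im w|/2$, with $C$ absolute.*

*(c) For $\Re w\ge1/T$ and $|\Im w|\le\ell^2$, we have $\mathcal L(w)=\mathcal L_z(w)\bigl(1+O(e^{-\ell^2})\bigr)$.*

*Proof.* For $\Re w\ge1$ we have trivially $\mathcal L(w)-\mathcal L_x(w)\ll x^{-1/2}$.

(a) Apply the maximum principle in the strip $0\le\Re w\le1$ to
$$\gamma(w)\,\psi(w\log X)\,\bigl(\mathcal L(w)-\mathcal L_y(w)\bigr)\,y^{w/2}.$$
This function tends to $0$ at infinity and is $O(1)$ on the right edge. On the left edge it is $O(\ell^5\Phi)$, by Proposition 4, (8) and (10). Now use the lower bound in (10).

(b) Cover the part of the strip where $n\le|\Im w|\le n+1$ by $O(e^{2\ell})$ discs of radius $1/\log z$. Apply Lemma 1(b) with $V\ll\ell$ and $k=\lceil\ell\rceil$. The probability of failure is
$$\ll e^{2\ell}\sum_{n\ge0}\Bigl(\frac{O(\ell^2)}{(C\ell+n/2)^2}\Bigr)^k,$$
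which is $o(1)$ if $C$ is large.

(c) We may assume $\Re w\le1$. By Proposition 4 and (b), the function $\gamma(w)(\mathcal L(w)-\mathcal L_z(w))z^{w/2}/(1+w)$ is at most $e^{O(\ell)}$ on both edges of the strip, and hence inside it. In the stated region this gives $|\mathcal L-\mathcal L_z|\le\exp(O(\ell^2)-\ell^3/2)$. By (b), $|\mathcal L_z|\ge\exp(-O(\ell^2))$ there. ∎

## 4. Proof of Theorem 1

We count the zeros of $\mathcal L'$ in $[0,1/2]$. Put $u_-=\ell^{30}/\log X$ and $u_+=\ell^{-30}$. By Proposition 5(c) and Cauchy's estimate, w.h.p.
$$\frac{\mathcal L'}{\mathcal L}(w)=\frac{\mathcal L_z'}{\mathcal L_z}(w)+O(e^{-\ell^2/2})\qquad(\Re w\ge2/T,\ |\Im w|\le2).\tag{13}$$
For $x\in\{y,z\}$, $|w|\le1$ and $|\arg w|\le1$, we have
$$-2w\frac{\mathcal L'_x}{\mathcal L_x}(w)=1+2w\sum_{p\le x}\frac{\chi(p)\log p}{p^{1/2+w}}+O\bigl(|w|\log(2D)+x^{-\Re w}\bigr).\tag{14}$$
The term $1$ comes from the squares of primes, because $\sum_p(\log p)p^{-1-2w}=1/(2w)+O(1)$.

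Suppose that $w=u$ is real and deterministic, with $u\le\ell^{-1/10}$ and $u\log x\to\infty$. Then (14) converges in law to $\mathcal N(1,1)$. Indeed, by Lemma 1, the primes above $x'=\exp(\sqrt{(\log x)/u})$ contribute $o(1)$ in $L^2$. Since $x'=X^{o(1)}$, by (2) each fixed moment of the remaining sum agrees up to $o(1)$ with that for $\mathbb X$. For $\mathbb X$ the summands are independent, centred and uniformly $o(1)$, and their total variance tends to $1$. So the moments tend to Gaussian moments. In particular, at each such point,
$$|\mathcal L'_x(u)/\mathcal L_x(u)|\ge1/(\ell u)\quad\text{w.h.p.}\tag{15}$$

### The two end ranges

Let $K=\ell^{1/10}$ and $1\le i\le300$.

*The range $[0,u_-]$.* Put $u=K^i/\log X$. By (6), $\mathbb E|Y_J(u)|^2\ll\log\ell$. So (7) gives $\mathcal L_y(u)\ge\ell^{-O(1)}\Phi$ w.h.p. Proposition 5(a) and Cauchy's estimate on $|w-u|\le u/2$ give
$$\mathcal L'(u)=\mathcal L_y'(u)+O(e^{-cK}\Phi\log X)$$
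for some $c>0$. With (15), this shows that $|\mathcal L'(u)|\ge\ell^{-O(1)}\Phi\log X$ w.h.p.

On the disc with diameter $[-1/\log X,2u]$, Proposition 4 and Cauchy's estimate give $|\mathcal L'|\le\ell^{O(1)}\Phi\log X$. By Lemma 3, $\mathcal L'$ has $O(K^2\log\ell)$ zeros in $[u/K,u]$. When $i=1$, the same bound holds for $[0,u]$. These intervals cover $[0,u_-]$.

*The range $[u_+,1/2]$.* Put $u=K^{-i}$. By (13) and (15), $|\mathcal L'(u)/\mathcal L(u)|\ge1/\ell$ w.h.p.

On the disc with diameter $[u/2,2Ku]$ we have $|\mathcal L'/\mathcal L|\le\ell^{O(1)}$ w.h.p. To see this, use (13), and apply Lemma 1(c) to the sum over primes, with $\ell^{O(1)}$ discs of radius $u_+/8$. The higher prime powers contribute $O(1/u_+)$. By Lemma 3, there are $O(K^2\log\ell)$ zeros in $[u,Ku]$.

Altogether, w.h.p.,
$$\mathcal L'\text{ has at most }\ell^{1/4}\text{ zeros, with multiplicity, in }[0,u_-]\cup[u_+,1/2].\tag{16}$$

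### The middle range

Let $I=[30\log\ell,\ \ell-30\log\ell]$ and
$$h(t)=-2e^{-t}\,\frac{\mathcal L'}{\mathcal L}(e^{-t}).$$
By Proposition 5(c), w.h.p. the zeros of $h$ in $I$ correspond to those of $\mathcal L'$ in $[u_-,u_+]$.

For $w=e^{-t}$, with $t$ complex and within distance $1$ of $I$, the prime sum in (14) has $V\ll1$. Lemma 1(c) gives $h\ll\sqrt{\log\ell}$ within distance $1/4$ of $I$. Hence w.h.p. $|h''|\le\log\ell$ on $I$. Gaussian tail bounds on unit intervals also give $|\mathcal G''|\le\log\ell$ on $I$ w.h.p.

Divide $I$ into $\lceil\ell^2\rceil$ equal cells with endpoints $t_i$, and put $u_i=e^{-t_i}$. Use (13) and (14), and discard the primes $p\le z_0$ by Lemma 1(c). W.h.p., for all $i$,
$$h(t_i)=1+\Upsilon_i+O(\ell^{-10}),\qquad\Upsilon_i=2u_i\sum_{z_0<p\le z}\frac{\chi(p)\log p}{p^{1/2+u_i}}.$$
Lemma 2 applies to the vector $\Upsilon$. The entries of $\sum a_pa_p^{\mathsf T}$ are
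$$4u_iu_j\Bigl(\frac1{(u_i+u_j)^2}+O(\ell^{20})\Bigr)=\operatorname{sech}^2\frac{t_i-t_j}2+O(\ell^{-40}).$$
After $\eta^2\mathrm{Id}$ is added, all eigenvalues are at least $\ell^{-8}$. The error matrix has Hilbert–Schmidt norm $O(\ell^{-38})$. By Pinsker's inequality, removing it changes the Gaussian law by $o(1)$ in total variation.

We can therefore couple $d$ and $\mathcal G$ so that $\Upsilon+\eta\mathbf n=(\mathcal G(t_i))_i+\eta\mathbf n'$ w.h.p., where $\mathbf n$ and $\mathbf n'$ are standard Gaussian vectors. Then w.h.p.
$$|h(t_i)-1-\mathcal G(t_i)|\le\ell^{-3}\quad\text{for all }i.$$
The probability that $|1+\mathcal G(t_i)|\le\ell^{-3}$ for some $i$ is $O(1/\ell)$. So w.h.p. $h$ and $1+\mathcal G$ have the same nonzero sign at every $t_i$.

Suppose that one of these two functions has two zeros, with multiplicity, in a cell. The second derivative bounds then force $|1+\mathcal G|\le2\ell^{-2}\log\ell$ at both endpoints of that cell. The joint density of these two values is $O(\ell)$. The probability that this happens in some cell is therefore
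$$O(\ell^2\cdot\ell\cdot\ell^{-4}\log^2\ell)=o(1).$$

Thus w.h.p. the zeros of $h$ in $I$ are simple, and there are exactly $\mathcal Z(I)$ of them. By (5) and (16),
$$|R_d-\mathcal Z([0,\ell])|\le2\ell^{1/4}\quad\text{w.h.p.}$$
Theorem 1 follows from (5). ∎

## 5. The lower bounds in Theorems 2 and 3

Write $\hat g(\tau)=\int g(t)e^{-i\tau t}\,dt$ and
$$\mathcal M(g)=\int|\hat g(\tau)|^2\bigl(1+|\tau|^{-1/2}\bigr)\,d\tau.$$

**Lemma 6.** *Let $g\in L^1(\mathbb R)\cap L^2(\mathbb R)$ be real. Suppose that $[0,U]$ is a union of $N+1$ intervals, on each of which $g\ge0$ or $g\le0$. Then*
$$\sup|\hat g|\le\int_{\mathbb R\setminus[0,U]}|g|+2\,\mathcal M(g)^{1/2}\,U^{1/3}\,(N+2)^{1/6}.$$

*Proof.* We may assume that the intervals have disjoint interiors. For $H>0$ let $g_H(t)=H^{-1}\int_t^{t+H}g$. Then $\sup|\hat g|\le\|g\|_1=\int|g|_H(t)\,dt$. We split this integral according to the position of the window $[t,t+H]$.

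- Windows disjoint from $[0,U]$ contribute at most $\int_{\mathbb R\setminus[0,U]}|g|$.
- Windows containing one of the $N+2$ endpoints contribute at most $\sqrt{(N+2)H}\,\|g\|_2$, by Cauchy–Schwarz.
- On the remaining windows $|g|_H=|g_H|$, so they contribute at most $\sqrt U\,\|g_H\|_2$.

By Plancherel, $\|g\|_2^2\le\mathcal M(g)$ and
$$\|g_H\|_2^2\le\frac1{2\pi}\int|\hat g(\tau)|^2\min\Bigl(1,\frac4{H^2\tau^2}\Bigr)d\tau\le H^{-1/2}\mathcal M(g).$$
Take $H=(U/(N+2))^{2/3}$. ∎

For the rest of this section, let $w=1/T+i\tau$, $s=\frac12+w$ and
$$\mathcal R(\tau)=\sum_{p\le z}\frac{\chi(p)\cos(\tau\log p)}{p^{1/2+1/T}}.$$
By Proposition 5, w.h.p., for all $|\tau|\le\ell^2$,
$$\log|\mathcal L(w)|=\mathcal R(\tau)+\tfrac12\log|\zeta(1+2w)|+O(\log\ell),\qquad|\mathcal R(\tau)|\le\ell^2.\tag{17}$$

**Lemma 7.** *W.h.p. $\int|\Gamma(s)\mathcal L(w)|^2(1+|\tau|^{-1/2})\,d\tau\le T\ell^{O(1)}$.*

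*Proof.* Proposition 4 and Stirling's formula give $|\Gamma(s)\mathcal L(w)|\le e^{O(\ell)-|\tau|/2}$. So the range $|\tau|>\ell^2$ is negligible.

By Lemma 1(c), w.h.p. $P_j\ll\sqrt{(j+1)\log\ell}$ for all $0\le j\le\log T$. This implies $|P_j|\le j/10+O(\log\ell)$. Let $\mathcal A$ be the event that these bounds and (17) hold.

Fix $|\tau|\le\ell^2$ and put $j=\lfloor\log\min(T,1+1/|\tau|)\rfloor$. Then $|\zeta(1+2w)|\ll e^j\log\ell$. The sum $V$ of the squared coefficients of $Y=\mathcal R(\tau)-P_j$ satisfies
$$V\le\tfrac12(\log T-j)+O(\log\ell).$$
To check this, suppose first that $|\tau|\le1$. The primes $p\le y_j$ have coefficients $O(e^{-j}p^{-1/2}\log p)$ and contribute $O(1)$. For $p>y_j$, use $\cos^2\theta=\frac12+\frac12\cos2\theta$. The oscillating part is $O(1)$, by (4) if $|\tau|\ge1/T$ and trivially otherwise. If $|\tau|>1$, then $j=0$ and $V=\frac12\log T+\frac12\log|\zeta(1+2w)|+O(1)$.

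On $\mathcal A$ we have $|Y|\le2\ell^2$, so
$$e^{2Y}\le1+2\sum_{0\le k\le\ell^3}\frac{(2Y)^{2k}}{(2k)!}.$$
By Lemma 1(b), the right side has mean $O(e^{2V})$. Hence (17) gives
$$\mathbb E\bigl[\mathbf 1_{\mathcal A}|\mathcal L(w)|^2\bigr]\le\ell^{O(1)}\,e^{j/5}\cdot e^j\cdot Te^{-j}\le\ell^{O(1)}\,T\,(1+1/|\tau|)^{1/5}.$$
This is integrable against $|\Gamma(s)|^2(1+|\tau|^{-1/2})$. Markov's inequality finishes the proof. ∎

**Lemma 8.** *With probability $1-O(\ell^{-2})$, we have $\max_{1\le\tau\le2}\mathcal R(\tau)\ge\log T-O(\log\ell)$.*

*Proof.* Apply Lemma 1(c) with discs of radius $\ell^{-10}$. With probability $1-O(\ell^{-10})$, the primes $p\le z_0$ contribute $O(\log\ell)$ to $\mathcal R$, uniformly on $[1,2]$.

Put $m=\lfloor\log(T/\ell^{10})\rfloor$ and $M=\lfloor\ell^{10}e^m\rfloor$. Let $\tau$ range over the points $1+n/M$, $0\le n<M$. Split the primes in $(z_0,z]$ into blocks $\ell^{10}e^{k-1}<\log p\le\ell^{10}e^k$, $1\le k\le m$, with the last block extended up to $z$.

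Let $\beta_k(\tau)$ be the contribution of block $k$ to $\mathcal R(\tau)$, plus $\eta\mathbf n_{k,\tau}$. Here the $\mathbf n_{k,\tau}$ are independent standard Gaussians, independent of $d$. Put $W_k=\beta_1+\dots+\beta_k$. With probability $1-O(e^{-\ell^2/3})$, all $|\mathbf n_{k,\tau}|\le\ell$, and then the added terms change each $W_m(\tau)$ by at most $1$.

We shall compute probabilities involving one or two values of $\tau$. By Lemma 2, we may treat the $\beta_k$ as Gaussian, at a total cost of $O(M^2e^{-\ell^3})$. In the Gaussian law, different blocks are independent. By (4) and Mertens' theorem,
$$\operatorname{Var}\beta_k(\tau)\asymp1,\qquad V_k(\tau):=\operatorname{Var}W_k(\tau)=\frac k2+O(1),$$
$$\operatorname{Cov}\bigl(\beta_k(\tau),\beta_k(\tau')\bigr)\ll\frac1{|\tau-\tau'|\,\ell^{10}e^k}\qquad(\tau\ne\tau').\tag{18}$$
Let $\mathcal C$ be the number of points $\tau$ for which the following event occurs:
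$$E_\tau=\bigl\{W_k(\tau)\le2V_k(\tau)+1\text{ for all }k\le m,\quad W_m(\tau)\ge2V_m(\tau)\bigr\}.$$

*First moment.* The walk $W_k$ is a Brownian motion $B$ sampled at the times $V_k$. The Cameron–Martin formula and the reflection principle give
$$\mathbb P(E_\tau)\ge e^{-2-2V_m}\,\mathbb P\Bigl(\max_{[0,V_m]}B\le1,\ B(V_m)\ge0\Bigr)\gg e^{-m}m^{-3/2}.$$
Hence $(\mathbb E\mathcal C)^2\gg\ell^{17}$.

*Distant pairs.* Let $|\tau-\tau'|\ge\ell^{-5}$. Outside probability $O(e^{-c\ell^2})$, all $2m$ increments are at most $\ell$ in absolute value. On that set, (18) shows that the joint density of the two walks is $1+O(\ell^{-3})$ times the product of their densities. Thus
$$\mathbb P(E_\tau\cap E_{\tau'})\le\bigl(1+O(\ell^{-3})\bigr)\mathbb P(E_\tau)\mathbb P(E_{\tau'}).$$

*Close pairs.* Let $|\tau-\tau'|<\ell^{-5}$. Let $b\le m$ be the least nonnegative integer with $|\tau-\tau'|\ge\ell^{-10}e^{-b}$, and take $b=m$ if $\tau=\tau'$. On $E_\tau\cap E_{\tau'}$,
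$$W_m(\tau)+W_m(\tau')-W_b(\tau')\ge2m-b-O(1).$$
By (18), the left side has variance $(2m-b)/2+O(1)$. The Gaussian tail bound gives $\mathbb P(E_\tau\cap E_{\tau'})\ll e^{b-2m}$.

There are $O(M^2\ell^{-5})$ close pairs with $b=0$, and $O(M^2\ell^{-10}e^{-b})$ for each $b\ge1$. Their total contribution to $\mathbb E\mathcal C^2$ is $O(\ell^{15})$.

It follows that $\operatorname{Var}\mathcal C\ll\ell^{-2}(\mathbb E\mathcal C)^2$. So with probability $1-O(\ell^{-2})$ some $E_\tau$ occurs, and then $W_m(\tau)\ge m-O(1)$. ∎

**Proof of the lower bound in Theorem 2.** Let
$$g(t)=e^{-(1/2+1/T)t}S(e^{-t}),\qquad U=T\ell^2.$$
By (1), $\hat g(\tau)=\Gamma(s)\mathcal L(w)$, and each sign change of $g$ gives a distinct zero of $F_d$ in $(0,1)$.

We have $|\zeta(1+2w)|\asymp1$ for $1\le\tau\le2$. So (17) and Lemmas 7 and 8 give, w.h.p.,
$$\sup|\hat g|\ge T\ell^{-O(1)},\qquad\mathcal M(g)\le T\ell^{O(1)}.\tag{19}$$
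Mellin inversion on the line with real part $1/2$, together with Proposition 4, gives $|g(t)|\le e^{O(\ell)-t/T}$. Also $\int_{-\infty}^0|g|\ll1$ trivially. Hence $\int_{\mathbb R\setminus[0,U]}|g|\ll1$. By Lemma 6, the number of sign changes of $g$ in $[0,U]$ is at least
$$T\ell^{-O(1)}=\frac{\log X}{(\log_2X)^{O(1)}}.\qquad∎$$

**Proof of Theorem 3.** Lemma 1(b),(c) and Lemma 2 hold with the independent signs $f(p)$ in place of $\chi(p)$. In Lemma 1 there is now no restriction on the length of the sum. Hence Lemma 8 holds for $f$ too.

Take $U=T\ell^2$ and
$$g(t)=e^{-(1/2+1/T)t}\sum_{n\le e^t}f(n).$$
Almost surely, the Dirichlet series of $f$ and its Euler product converge for $\Re s>1/2$. So $\hat g(\tau)=s^{-1}\prod_p(1+f(p)p^{-s})$.

By orthogonality, $\mathbb Eg(t)^2\le e^{-2t/T}$ and $\mathbb E|\hat g(\tau)|^2\ll T/|s|^2$. Thus, with probability $1-O(\ell^{-2})$, we have $\int_{\mathbb R\setminus[0,U]}|g|\le1$ and $\mathcal M(g)\le T\ell^2$.

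Apply Lemma 1(c) with discs of radius $1/(4T)$. With probability $1-O(1/T)$, we get $\sum_{p>z}f(p)p^{-s}\ll1$ for all $\tau\in[1,2]$. Then $\log|\hat g(\tau)|=\mathcal R(\tau)+O(1)$ on $[1,2]$.

So (19) holds with probability $1-O(\ell^{-2})$. By Lemma 6, the partial sums then have at least $\ell^{-O(1)}\log X$ sign changes in $[1,e^U]\subset[1,X]$. Apply the Borel–Cantelli lemma along $X=\exp(e^n)$, and use that the number of sign changes is nondecreasing in $x$. ∎

## 6. The upper bound in Theorem 2

Fix an integer $r\ge1$, on which implied constants may depend. Put $K=X^{1/(2r)}$ and $q=|d|$. Let $Y\in\{K,K^2,\dots,K^r\}$ and $H=Y/K$.

**Lemma 9.** *For primes $p\in(Y,2Y]$ and integers $m\ge1$, let $c_p(m)$ be numbers not depending on $d$. Suppose that, uniformly,*
$$c_p(p)=1+o(1),\qquad c_p(m)\ll(1+|m-p|/H)^{-4}.$$
*Then w.h.p. $|\sum_m\chi(m)c_p(m)|\ge1/2$ for some $p$.*

*Proof.* Let $\Pi\asymp Y/\log Y$ be the number of these primes. It suffices to show that w.h.p.
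$$\sum_{p,m}\chi(pm)c_p(m)=(1+o(1))\Pi.$$
The terms with $p\mid m$ give $(1+o(1))\Pi$, because $d$ has $O(1)$ prime factors above $K$.

Next consider the terms with $p\nmid m$ and $m\le3Y$. If $p_1m_1p_2m_2$ is a square, one of two cases occurs.

- We have $p_1=p_2$, and $m_1m_2$ is a square. There are $O(Y\log Y)$ such pairs $(m_1,m_2)$, and $\sum_p|c_p(m_1)|\ll H$.
- We have $p_1\mid m_2$ and $p_2\mid m_1$. Then $(p_1,m_1)$ determines $(p_2,m_2)$ up to $O(1)$ choices, and $\sum_{p,m}|c_p(m)|\ll YH$.

Since $Y^2\le X$, (3) shows that these terms have mean square at most $X^{o(1)}Y^2/K=o(\Pi^2)$.

Finally consider the terms with $p\nmid m$ and $M<m\le2M$, where $M=3\cdot2^nY$ and $n\ge0$. By (3), their mean square is
$$\ll_\delta(XM)^\delta(1+YM/X)\,YM\,(H/M)^8\ll(XM)^\delta H^8M^{-6}.$$
For small $\delta$, the corresponding $L^2$-norms sum to $o(\Pi)$. Chebyshev's inequality finishes the proof. ∎

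We apply the lemma in two ways. First, let $\phi$ be a smooth probability density supported in $[-1,1]$, and take
$$c_p(m)=e^{(p-m)/Y}\int\phi(v)e^{i(p-m)v/H}\,dv.$$
Then
$$\sum_m\chi(m)c_p(m)=e^{p/Y}\int\phi(v)e^{ipv/H}\,S\Bigl(\frac1Y+\frac{iv}H\Bigr)\,dv.$$
So w.h.p. $|S|\gg1$ at some point $1/Y+iv/H$ with $|v|\le1$.

Second, let $\mathfrak g$ be the Gauss sum of $\chi$, so that $|\mathfrak g|=\sqrt q$. Expand $\chi$ in additive characters and use the partial fraction expansion of $1/(e^w-1)$. This gives
$$S'''(w)=-\frac6{\mathfrak g}\sum_{m\in\mathbb Z}\frac{\chi(m)}{(w-2\pi im/q)^4}.$$
For each of the two possible values of $\chi(-1)$, apply the lemma with
$$c_p(m)=\bigl(1+i(p-m)/H\bigr)^{-4}+\chi(-1)\bigl(1+i(p+m)/H\bigr)^{-4}.$$
W.h.p., $|S'''|\gg q^{-1/2}(q/H)^4$ at some point $2\pi(H+ip)/q$. By Cauchy's estimate, $|S|\gg\sqrt q/H\gg1$ somewhere within distance $\pi H/q$ of that point.

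Now put $\varphi(w)=F_d(e^{1/q-w})$, so that $|\varphi|\le eq$ for $\Re w\ge0$. Let $x$ be one of the $2r$ numbers $K^{-i}$ or $K^i/q$, with $1\le i\le r$. By (1) and the two applications above, w.h.p. there is for each such $x$ a point $a$ with
$$\Re a\ge x/K,\qquad|a|\le3Kx,\qquad|\varphi(a)|\gg1.$$
Consider the disc with diameter $[0,2K^4x]$. The concentric disc with $1-K^{-6}$ times its radius contains both $a$ and the interval $[x/K^2,K^2x]$. By Lemma 3, $\varphi$ has $O(K^{12}\log X)$ zeros in that interval.

These $2r$ intervals cover $[1/q,1]$. Since $F_d$ has no zero in $(0,1/2]$, they account for all zeros of $F_d$ in $(0,1)$. Hence w.h.p.
$$N_d\ll_rX^{6/r}\log X.$$
Taking $r>6/\varepsilon$ completes the proof of Theorem 2. ∎
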